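\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Denjoy-type theorems]{Denjoy-type theorems for generalized interval exchange maps and dilation surfaces}
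\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an injective map of the circle which is continuous and increasing on each of finitely many arcs. We prove that, for almost every $t$, either all infinite orbits of $f+t$ converge to periodic orbits, or $f+t$ is minimal and conjugate to a linear interval exchange. No smoothness is assumed. The same dichotomy holds in almost every direction on every dilation surface. Thus wandering intervals and Cantor limit sets occur only for a null set of parameters, in every genus. This proves Ghazouani's Morse--Smale conjecture for all non-minimal directions, and proves it in full for surfaces containing a cylinder of angle at least $\pi$. The proof rests on the boundary behavior of a matrix-valued Schur function.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper shows that Denjoy's theorem, which is false on surfaces of higher genus, holds there for almost every value of a rotation parameter. We first recall the problem. Let $\T=\R/\Z$. Denjoy \cite{De32} proved that an orientation-preserving $C^2$ diffeomorphism of $\T$ either has a periodic orbit or is conjugate to a rotation. In higher genus, circle diffeomorphisms are replaced by \emph{generalized interval exchange maps}, that is, injective maps
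\begin{equation}\label{1.1}
f\colon I_1\cup\dots\cup I_d\to\T,\qquad f \text{ continuous and increasing on each arc } I_j .
\end{equation}
Here smoothness no longer helps. Even piecewise affine bijections can have wandering intervals and Cantor limit sets \cite{Le87}, \cite{CG97}, \cite{Co02}, \cite{BHM10}. Marmi, Moussa, and Yoccoz \cite{MMY10} showed that in genus at least two such examples exist for almost every combinatorial rotation number. It is then natural to ask whether this behavior can occupy a set of positive Lebesgue measure in the family
\begin{equation}\label{1.2}
f_t=f+t \pmod 1,\qquad t\in\R .
\end{equation}

We prove in Section~\ref{s4} that it cannot. For \emph{every} $f$ as in \eqref{1.1} and almost every $t$, either
\begin{equation}\label{1.3}
\text{each infinite orbit of $f_t$ converges to a periodic orbit,}
\end{equation}
or
\begin{equation}\label{1.4}
\text{$f_t$ is minimal and conjugate to a linear interval exchange.}
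\end{equation}
In particular, \eqref{1.3} holds for almost every $t$ whenever the range of $f$ omits an arc.

The geometric counterpart of \eqref{1.2} is the family of straight-line foliations on a dilation surface, a surface obtained by gluing polygons by maps $w\mapsto aw+b$, $a>0$. Ghazouani conjectured that almost every direction on such a surface is Morse--Smale, unless it is a translation surface \cite{Gh19}. Apart from countably many directions, there are two ways in which a direction can fail to be Morse--Smale. It can be minimal, or it can have a limit set which is transversally a Cantor set (cf.\ \cite{Sc24}, \cite{FSU25}). We prove that directions of the second kind form a null set on every dilation surface. This settles the conjecture for all surfaces without minimal directions, and its analog for all surfaces with boundary. We do not prove that the minimal directions form a null set, so the conjecture for a general closed surface is reduced to that statement but not established.

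Our main tool is a lower bound for the anisotropic energy
\begin{equation}\label{1.5}
\cD_{\theta,y}(\alpha)=\int\big(y^{-1}\alpha(e_\theta)^2+y\,\alpha(e_{\theta+\pi/2})^2\big)\,dx\,ds,
\qquad e_\theta=(\cos\theta,\sin\theta),
\end{equation}
of real closed $1$-forms $\alpha$. Fix a nonempty open set $U$. For almost every $\theta$, we show that
\begin{equation}\label{1.6}
\cD_{\theta,y}(\alpha)\ge\delta(\theta)\dist(\alpha,\{\text{exact forms}\})^2
\quad\text{if $\alpha=0$ on $U$,}
\end{equation}
with $\delta(\theta)>0$ independent of $y$ as $y\downarrow0$. On the other hand, smoothing a non-atomic invariant measure in direction $\theta$ produces closed forms with a fixed nonzero period and energy tending to zero. By \eqref{1.6}, such a measure must charge every open set, and the dichotomy follows. No distortion estimate is needed, which is why the regularity of $f$ plays no role.

The paper is arranged as follows. Section~\ref{s2} contains the topological facts we need, together with a H\"older bound for invariant measures which holds for almost every $t$. In Section~\ref{s3} we construct a contractive analytic matrix function and deduce \eqref{1.6} from its boundary values. Section~\ref{s4} contains the principal results, first for the maps \eqref{1.2} and then for dilation surfaces.

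The earlier measure-theoretic results known to us concern genus one, contractions, or particular surfaces. For circle maps with a gap or a flat piece we refer to \cite{Ke80}, \cite{Bo85}, \cite{Ve89}, and for smooth circle homeomorphisms to \cite{Sw88}, \cite{Ts92}. Nogueira, Pires, and Rosales \cite{NPR18} proved almost sure asymptotic periodicity in the family \eqref{1.2} for piecewise affine contractions with a common slope, without assuming injectivity. Almost every direction is known to be Morse--Smale on certain explicit surfaces of genus two \cite{BFG20}, \cite{BS20}, and the corresponding statement is known for one-holed tori \cite{BG19}. Topological genericity was established by Liousse \cite{Li95}, and density of the directions of closed leaves by Boulanger, Ghazouani, and Tahar \cite{BGT}. The results of \cite{GU23} and \cite{TU22} on the absence of wandering intervals use a different notion of ``almost every,'' which refers to the combinatorial rotation number.

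Several ideas in the proof have a history. Making the parameter in \eqref{1.2} complex, so as to obtain a family of Riemann surfaces, is Arnold's construction of the complex rotation number; see Buff and Goncharuk \cite{BG15}, who estimate it by length--area arguments. The use of Hodge norms along such families follows Forni \cite{Fo02}. Shiga \cite{Sh86} applied boundary uniqueness theorems to holomorphic families of Riemann surfaces. The Neumann series in Section~\ref{s3} is the classical one for the Beltrami equation \cite{AB60}, and the count of itineraries in Section~\ref{s2} is a version of the polynomial count of simple arcs in \cite{BS85}.

\section{Generalized Interval Exchange Maps}\label{s2}

We work under the following assumption.

\begin{hypothesis}\label{h2.1}
Let $I_1,\dots,I_d$ be pairwise disjoint open arcs of $\T$, each with two distinct endpoints, and let $I_1',\dots,I_d'$ be a second such family. Put $I=\bigcup_jI_j$ and $I'=\bigcup_jI_j'$. Suppose that $f\colon I\to I'$ maps each $I_j$ onto $I_j'$ by an orientation-preserving homeomorphism.
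\end{hypothesis}

The arcs need not fill the circle, and an orbit stops when it leaves the domain. Maps defined on all of $\T$ are included by deleting finitely many points. If $f$ satisfies Hypothesis~\ref{h2.1}, then so do $f^{-1}$ and the maps $f_t$ in \eqref{1.2}.

\begin{definition}\label{d2.2}
Suppose $g$ satisfies Hypothesis~\ref{h2.1}, and let $g_j$ be the continuous extension of $g|_{I_j}$ to $\overline{I_j}$. \\
(i) A \emph{cycle} is a sequence $p_0,\dots,p_n=p_0$, $n\geq 1$, with $p_k\in\overline{I_{j_k}}$ and $p_{k+1}=g_{j_k}(p_k)$. It is \emph{singular} if some $p_k$ is an endpoint of $I_{j_k}$. Otherwise it is a periodic orbit of $g$. \\
(ii) A point is \emph{nontrivial} if its forward and backward orbits are both infinite and neither converges to a periodic orbit. \\
(iii) $\cM(g)$ is the set of non-atomic ergodic probability measures $\mu$ with $\mu(I)=1$ and $g_*\mu=\mu$.
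\end{definition}

Here an orbit is called infinite if it never stops, so that periodic orbits are included. By the ergodic theorem, $\mu$-a.e.\ point is nontrivial for each $\mu\in\cM(g)$.

The first lemma is a version of the Poincar\'e--Bendixson theorem. We include the short proof.

\begin{lemma}\label{l2.3}
Suppose $g$ and $f$ satisfy Hypothesis~\ref{h2.1}. \\
(i) If $\mu\in\cM(g)$, then $\supp\mu$ contains no periodic point. \\
(ii) If $g$ has no singular cycle, then each infinite forward or backward orbit either converges to a periodic orbit, or accumulates on all of $\supp\mu$ for some $\mu\in\cM(g)$. \\
(iii) The map $f_t$ has a singular cycle for at most countably many $t$.
\end{lemma}

\begin{proof}
Let $p$ have period $n$. Then $G=g^n$ is an increasing local homeomorphism fixing $p$. For $z$ near $p$, either $G$ or $G^{-1}$ maps the segment $[p,z]$ into itself. Accordingly, the forward or the backward orbit of $z$ converges to a periodic orbit. Hence no point near $p$ is nontrivial, which proves (i).

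For (ii) it suffices to treat a forward orbit, starting at $x$, say. Suppose first that it accumulates at a periodic point $p$. If $G$ maps $[p,z]$ into itself for some point $z$ of the orbit close to $p$, we are done. Otherwise $G^{-1}$ maps $[p,z]$ into itself for points $z$ of the orbit arbitrarily close to $p$. Since $g$ is injective, $x$ then lies in $\bigcup_{k<n}g^k([p,z])$. Letting $z\to p$, we see that $x$ lies on the orbit of $p$.

Now suppose that the orbit accumulates at no periodic point, and let $\nu$ be a weak limit of its empirical measures. If $\nu(\{p\})=a>0$, then every neighborhood of $p$ is visited, arbitrarily late, at two times at most $2/a$ apart. Passing to a subsequence with a fixed itinerary gives a cycle through $p$. This cycle is not singular, so $p$ is periodic, a contradiction. Thus $\nu$ is non-atomic. It follows that $\nu(I)=1$, that $g$ is continuous $\nu$-a.e., and that $\nu$ is invariant. Almost every ergodic component of $\nu$ is supported in the limit set of the orbit. Such a component is not periodic, and hence belongs to $\cM(g)$.

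For (iii), start a singular cycle at an endpoint $p_0$ and lift it to $\R$. It takes the form $p_{k+1}=F_k(p_k)+t$, $p_n=p_0$, where the $F_k$ are lifts of the closed branches of $f$. There are countably many choices of $p_0,F_0,\dots,F_{n-1}$. For each choice $p_n$ is strictly increasing in $t$, so at most one $t$ occurs.
\end{proof}

The next result takes the place of any regularity assumption on $f$.

\begin{theorem}\label{t2.4}
Assume Hypothesis~\ref{h2.1}. There is $\beta>0$ such that for a.e.\ $t$ there is $C<\infty$ with
\begin{equation}\label{2.1}
\mu(J)\le C|J|^\beta\quad\text{for all arcs $J$ and all $\mu\in\cM(f_t)$.}
\end{equation}
\end{theorem}

\begin{proof}
Subdividing the arcs does not change $\cM(f_t)$. We may therefore assume $|I_j|,|I_j'|<1/4$, and we restrict $t$ to an interval $T$ of length $1/4$. Identify each $I_j$ with an interval of $\R$. For each pair $j,k$ there is then a lift $F_{jk}$ of $f|_{I_j}$ such that $f_t(x)=F_{jk}(x)+t$ whenever $t\in T$, $x\in I_j$, and $f_t(x)\in I_k$.

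Call a word $w=(j_0,\dots,j_n)$ \emph{realized} if, for some $t\in T$, there is a nontrivial point $x_0$ with $x_k=f_t^k(x_0)\in I_{j_k}$ for $0\le k\le n$. We first show that
\begin{equation}\label{2.2}
\#\{\text{realized words }(j_0,\dots,j_n)\}\le(n+2)^{d+3}.
\end{equation}
The points $x_0,\dots,x_n$ are distinct. Label them in circular order, starting from a fixed point outside $I$. Record the number of points in each $I_j$ and the labels of $x_0,x_1,x_n$. These data tell us which labels lie in which arc. They also determine the circular order of the images of the points other than $x_n$, because $f_t$ is increasing on each arc and the circular order of the arcs $I_j'+t$ does not depend on $t$. These images are exactly the points other than $x_0$, and we know that $x_0$ is sent to $x_1$. Hence the action of $f_t$ on labels is determined, and so is $w$. This proves \eqref{2.2}.

Next fix $w$ with $j_n=j_0$ and fix $r>0$. Let $E_w^{\pm}(r)$ be the set of $t\in T$ for which $w$ is realized with $0<\pm(x_n-x_0)<r$. We claim that
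\begin{equation}\label{2.3}
\operatorname{diam}E_w^\pm(r)\le r .
\end{equation}
By the reflection $(x,t)\mapsto(-x,-t)$ it suffices to treat $E_w^-(r)$. Suppose it contains $t$ and $t'\ge t+r$, with orbits $(x_k)$ and $(x_k')$. Write $F_k=F_{j_kj_{k+1}}$, and observe that
\begin{equation}\label{2.4}
x_k'\ge x_k\quad\text{implies}\quad x_{k+1}'\ge x_{k+1}+r .
\end{equation}

If $x_0'\ge x_0$, then $F_k+t'$ maps $[x_k,x_k']$ into $[x_{k+1}+r,x_{k+1}']$ for each $k<n$. Hence $f_{t'}^n$ maps $[x_0,x_0']$ continuously and increasingly into $[x_n+r,x_n']\subset[x_0,x_0']$. The forward orbit of $x_0'$ then converges to a periodic orbit, a contradiction.

If $x_0'<x_0$, then $x_n'<x_0'<x_0<x_n+r$, and \eqref{2.4} forces $x_k'<x_k$ for all $k<n$. The image of $[x_k',x_k]$ under $F_k+t'$ contains $[x_{k+1}',x_{k+1}+r]$. For $k=n-1$ this interval contains $[x_0',x_0]$. Hence $f_{t'}^{-n}$ maps $[x_0',x_0]$ continuously and increasingly into itself. The backward orbit of $x_0'$ then converges to a periodic orbit, again a contradiction. This proves \eqref{2.3}.

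Take $q=2^m$ and $r=q^{-d-5}$. By \eqref{2.2} and \eqref{2.3}, the union of the sets $E_w^\pm(r)$ over all words with $1\le n\le q$ has outer measure at most $2rq(q+2)^{d+3}=O(2^{-m})$. By the Borel--Cantelli lemma, a.e.\ $t\in T$ lies outside this union for all large $m$. For such $t$ and $m$, let $J\subset I_j$ be an interval with $|J|<r$. No nontrivial point of $J$ returns to $J$ within $q$ steps. Thus $J,f_t^{-1}J,\dots,f_t^{-q}J$ are disjoint modulo $\mu$, and $\mu(J)\le1/q$. This gives \eqref{2.1} with $\beta=1/(d+5)$.
\end{proof}

\section{An Energy Inequality}\label{s3}

Throughout this section $Y$ is a connected surface, in general noncompact, with an atlas of complex coordinates $w=x+is$ whose transition maps are of the form $w\mapsto aw+b$, $a>0$. Let $\cH$ be the Hilbert space of complex $1$-forms on $Y$ with
\begin{equation}\label{3.1}
\|\alpha\|^2=\int_Y\big(|\alpha(\partial_x)|^2+|\alpha(\partial_s)|^2\big)\,dx\,ds<\infty .
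\end{equation}
Both \eqref{3.1} and the energy \eqref{1.5} are independent of the chart. Write $\alpha=\alpha^++\alpha^-$, where $\alpha^+$ is a multiple of $dw$ and $\alpha^-$ is a multiple of $d\bar w$. This gives an orthogonal decomposition $\cH=\cH^+\oplus\cH^-$. We use the Hermitian form
\begin{equation}\label{3.2}
[\alpha,\gamma]=i\int_Y\alpha\wedge\bar\gamma
=\langle\alpha^+,\gamma^+\rangle-\langle\alpha^-,\gamma^-\rangle .
\end{equation}

The maps of Section~\ref{s2} may be too rough to define a Riemann surface by gluing. We therefore isolate the few properties of exact and closed forms that the argument uses.

\begin{hypothesis}\label{h3.1}
Let $\cE\subset\cZ$ be closed subspaces of $\cH$, invariant under complex conjugation, such that
\begin{equation}\label{3.3}
dC_0^\infty(Y)\subset\cE,\qquad[\cE,\cZ]=0,\qquad\dim(\cZ/\cE)<\infty .
\end{equation}
Let $U\subset Y$ be open and nonempty, and let $\chi$ be the characteristic function of $Y\setminus U$.
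\end{hypothesis}

Put $\cN=\cZ\ominus\cE$. We assume $\cN\ne\{0\}$, since otherwise the final result of this section is trivial. Define
\[
\cE^\pm=\{e^\pm\mid e\in\cE\},\qquad\cK^\pm=\{h^\pm\mid h\in\cN\}.
\]
For $e\in\cE$ the relation $[e,e]=0$ says that $\|e^+\|=\|e^-\|$. Thus $\cE^\pm$ are closed, and $e^-\mapsto e^+$ is an isometry of $\cE^-$ onto $\cE^+$. Extending it by zero on $\cH^-\ominus\cE^-$, we obtain a partial isometry $S\colon\cH^-\to\cH^+$. For $h\in\cN$ and $e\in\cE$ we have both $\langle h,e\rangle=0$ and $[h,e]=0$. Therefore
\begin{equation}\label{3.4}
\cK^\pm\perp\cE^\pm .
\end{equation}
In particular, each $\kappa\in\cK^+$ is orthogonal to $(d\phi)^+$ for all $\phi\in C_0^\infty(Y)$. By Weyl's lemma, $\kappa$ is a holomorphic $1$-form on $Y$.

Since the transition maps have real derivative, the formula $\sigma(u\,dw)=\chi u\,d\bar w$ defines a contraction $\sigma\colon\cH^+\to\cH^-$. For $|\lambda|<1$ and $\kappa\in\cK^+$, define $\omega=\omega(\lambda,\kappa)\in\cH$ by
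\begin{equation}\label{3.5}
\omega^+=(1-\lambda S\sigma)^{-1}\kappa,\qquad\omega^-=\lambda\sigma\omega^+,
\end{equation}
so that $\omega^+=\kappa+S\omega^-$. With $P$ the orthogonal projection onto $\cK^-$, put
\begin{equation}\label{3.6}
B(\lambda)\kappa=P\omega^-,\qquad M(\lambda)\kappa=(1-\chi)\omega^+ .
\end{equation}
Both $B$ and $M$ are analytic in the unit disk, and $B$ is matrix-valued.

\begin{lemma}\label{l3.2}
Assume Hypothesis~\ref{h3.1}. Let $|\lambda|<1$ and $\kappa\in\cK^+$. Then
\begin{equation}\label{3.7}
\|B(\lambda)\kappa\|^2+\|M(\lambda)\kappa\|^2+(1-|\lambda|^2)\|\chi\omega^+\|^2\le\|\kappa\|^2 .
\end{equation}
Moreover, if $\alpha\in\cZ$ and $h$ is its orthogonal projection onto $\cN$, then
\begin{equation}\label{3.8}
[\omega,\alpha]=\langle\kappa,h^+\rangle-\langle B(\lambda)\kappa,h^-\rangle .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{3.4}, $\kappa$ is orthogonal to $S\omega^-$, and
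$\|\omega^-\|^2\ge\|S\omega^-\|^2+\|P\omega^-\|^2$. Hence
\[
[\omega,\omega]=\|\kappa\|^2+\|S\omega^-\|^2-\|\omega^-\|^2\le\|\kappa\|^2-\|B(\lambda)\kappa\|^2 .
\]
On the other hand, the second equation in \eqref{3.5} gives
\[
[\omega,\omega]=\|M(\lambda)\kappa\|^2+(1-|\lambda|^2)\|\chi\omega^+\|^2 .
\]
This proves \eqref{3.7}. For $e\in\cE$ we have
$[\omega,e]=\langle S\omega^-,Se^-\rangle-\langle\omega^-,e^-\rangle=0$.
Thus $[\omega,\alpha]=[\omega,h]$, and \eqref{3.8} follows from \eqref{3.4}.
\end{proof}

Inequality \eqref{3.7} shows that $B$ is a Schur function and that $1-B^*B\ge M^*M$. This analytic minorant keeps the boundary values of $B$ strictly contractive.

\begin{lemma}\label{l3.3}
Assume Hypothesis~\ref{h3.1}. For a.e.\ $\zeta$ on the unit circle,
\begin{equation}\label{3.9}
\limsup_{r\uparrow1}\|B(r\zeta)\|<1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $M(0)\kappa=(1-\chi)\kappa$. Since $\kappa$ is holomorphic and $Y$ is connected, $M(0)$ is injective. Let $L\colon\cH\to\cK^+$ be a bounded left inverse of $M(0)$, and let $N=\dim\cK^+$. By \eqref{3.7}, $\|M(\lambda)\|\le1$. Hence
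\[
D(\lambda)=\det(LM(\lambda))
\]
is a bounded analytic function with $D(0)=1$. Such a function has nonzero radial limits almost everywhere \cite[Theorem~2.2]{Du70}. The smallest singular value of $LM(\lambda)$ is at least $|D(\lambda)|\,\|L\|^{1-N}$. Therefore
$\|M(\lambda)\kappa\|\ge|D(\lambda)|\,\|L\|^{-N}\|\kappa\|$, and \eqref{3.7} yields
\[
\|B(\lambda)\|^2\le1-|D(\lambda)|^2\|L\|^{-2N}. \qedhere
\]
\end{proof}

We can now prove the inequality announced in \eqref{1.6}.

\begin{theorem}\label{t3.4}
Assume Hypothesis~\ref{h3.1}. For a.e.\ $\theta$ there are $\delta>0$ and $y_0>0$ such that
\begin{equation}\label{3.10}
\cD_{\theta,y}(\alpha)\ge\delta\dist(\alpha,\cE)^2
\end{equation}
for all $0<y<y_0$ and all real $\alpha\in\cZ$ which vanish a.e.\ on $U$.
\end{theorem}

\begin{proof}
Let $h$ be the projection of $\alpha$ onto $\cN$. It is real, so
$\|h^+\|^2=\|h^-\|^2=\frac12\dist(\alpha,\cE)^2$. Take
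\[
\kappa=h^+,\qquad\lambda=-re^{2i\theta},\qquad y=\frac{1-r}{1+r},\quad 0<r<1 .
\]
By \eqref{3.8},
\begin{equation}\label{3.11}
|[\omega,\alpha]|\ge(1-\|B(\lambda)\|)\|\kappa\|^2 .
\end{equation}
Write $\omega^+=u\,dw$ and $\alpha=a\,dw+\bar a\,d\bar w$. Since $a=0$ on $U$,
\[
[\omega,\alpha]=2\int_Y\chi u\,(\bar a-\lambda a)\,dx\,ds .
\]
With $b=ae^{i\theta}$ we have $\alpha(e_\theta)=2\Re b$ and $\alpha(e_{\theta+\pi/2})=-2\Im b$, while
\[
|\bar a-\lambda a|^2=|\bar b+rb|^2=(1+r)^2(\Re b)^2+(1-r)^2(\Im b)^2 .
\]
The Cauchy--Schwarz inequality and \eqref{3.7} now give
\begin{equation}\label{3.12}
|[\omega,\alpha]|^2\le\frac{2\|\kappa\|^2}{1-r^2}\int_Y|\bar a-\lambda a|^2\,dx\,ds
=\tfrac12\|\kappa\|^2\,\cD_{\theta,y}(\alpha).
\end{equation}
Combining \eqref{3.11} and \eqref{3.12}, we obtain
\[
\cD_{\theta,y}(\alpha)\ge\big(1-\|B(-re^{2i\theta})\|\big)^2\dist(\alpha,\cE)^2 .
\]
Lemma~\ref{l3.3} completes the proof.
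\end{proof}

\begin{remark}\label{r3.5}
Letting $U$ run through a countable base of the topology of $Y$, we obtain a single null set of directions outside of which Theorem~\ref{t3.4} holds for every nonempty open $U$. The constants $\delta$ and $y_0$ depend on $\theta$ and $U$.
\end{remark}

\section{Denjoy-Type Theorems}\label{s4}

We begin with the family \eqref{1.2}. A \emph{linear interval exchange} is a map as in Hypothesis~\ref{h2.1} which is a rotation on each arc and whose domain omits only finitely many points.

\begin{theorem}\label{t4.1}
Assume Hypothesis~\ref{h2.1}. For a.e.\ $t\in\R$, exactly one of the following holds. \\
(i) Every infinite forward or backward orbit of $f_t$ converges to a periodic orbit. \\
(ii) The sets $\T\setminus I$ and $\T\setminus I'$ are finite, every infinite forward or backward orbit of $f_t$ is dense in $\T$, and $f_t$ is conjugate to a linear interval exchange by a H\"older continuous homeomorphism.
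\end{theorem}

\begin{proof}
\emph{Step 1. The spaces $\cE$ and $\cZ$.} Let $Y=\T\times(0,1)$, with coordinates $(x,s)$. Consider the continuous functions $V\colon\R\times[0,1]\to\C$ with the following three properties.
\begin{itemize}
\item The difference $p(V)=V(x+1,s)-V(x,s)$ is constant, and the distributional differential $dV$ belongs to $\cH$.
\item The functions $V_0=V(\cdot,0)$ and $V_1=V(\cdot,1)$ are locally of bounded variation.
\item As measures on $\T$, $dV_1$ is carried by $I$, and $dV_0=f_*(dV_1)$.
\end{itemize}
Fix a lift of each $I_j$ and a lift $F_j$ of $f|_{I_j}$. Then $V_0\circ F_j-V_1$ is a constant $c_j(V)$ on $I_j$. Let $\cZ$ be the closure in $\cH$ of the forms $dV$. Let $\cE$ be the closure of those with $p(V)=c_1(V)=\dots=c_d(V)=0$. Then $dC_0^\infty(Y)\subset\cE$ and $\dim(\cZ/\cE)\le d+1$.

Let $V$ and $W$ be two such functions, with $p(V)=0$ and all $c_j(V)=0$. Then
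\[
\int_YdV\wedge dW=\int_\T V_0\,dW_0-\int_\T V_1\,dW_1
=\int_I(V_0\circ f-V_1)\,dW_1=0 .
\]
The first equality is Stokes' formula. It is justified by mollifying in $x$, since $V$ is continuous and the boundary values of $W$ have bounded variation. Thus $\cE$ and $\cZ$ satisfy Hypothesis~\ref{h3.1}. The functional $\alpha\mapsto\int_Y\alpha(\partial_x)\,dx\,ds$ has norm one, vanishes on $\cE$, and equals $p(V)$ on $dV$. Hence
\begin{equation}\label{4.1}
\dist(dV,\cE)\ge|p(V)| .
\end{equation}

Write $t=\cot\theta$, $0<\theta<\pi$. From now on we exclude the null sets of parameters given by Lemma~\ref{l2.3}\,(iii), Theorem~\ref{t2.4}, and Remark~\ref{r3.5}.

\emph{Step 2. Every $\mu\in\cM(f_t)$ has support $\T$.} By \eqref{2.1}, $\mu$ has finite logarithmic energy, that is,
\begin{equation}\label{4.2}
\sum_{k\ne0}\frac{|\hat\mu(k)|^2}{2|k|}
=-\iint\log|2\sin\pi(x-x')|\,d\mu(x)\,d\mu(x')<\infty .
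\end{equation}
Let $H\colon\R\to\R$ be a distribution function of $\mu$, so that $H(\xi+1)=H(\xi)+1$. Let $K$ be a smooth even probability density supported in $[-1,1]$, and put $\varrho(s)=\min(s,1-s)$. For $0<y<1$ define
\begin{equation}\label{4.3}
W(\xi,s)=\int H(\xi-y\varrho(s)v)K(v)\,dv,\qquad V(x,s)=W(x+t(1-s),s).
\end{equation}
Then $V$ is continuous, $V_1=H$, $V_0=H(\cdot+t)$, and $p(V)=1$. The invariance of $\mu$ under $f_t$ says precisely that $dV_0=f_*(dV_1)$.

The function $\Phi=|\hat K|^2+|\hat K'|^2/(4\pi^2)$ is bounded and integrable on $\R$. Parseval's identity therefore gives
\begin{align}
\int_0^1\!\!\int_0^1\big(y|\partial_\xi W|^2+y^{-1}|\partial_sW|^2\big)\,d\xi\,ds
&=y+\sum_{k\ne0}|\hat\mu(k)|^2\,y\int_0^1\Phi(ky\varrho(s))\,ds\notag\\
&\le y+C\sum_{k\ne0}|\hat\mu(k)|^2\min(y,|k|^{-1}).\label{4.4}
\end{align}
By \eqref{4.2} and dominated convergence, the right-hand side is finite and tends to zero as $y\downarrow0$. In particular, $dV\in\cZ$. The vector $e_\theta$ is parallel to $(t,1)$, and
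\[
(t\partial_x+\partial_s)V=\partial_sW,\qquad\partial_xV=\partial_\xi W .
\]
Hence $\cD_{\theta,y}(dV)$ is at most a constant, depending only on $t$, times the left-hand side of \eqref{4.4}. Consequently
\begin{equation}\label{4.5}
\lim_{y\downarrow0}\cD_{\theta,y}(dV)=0 .
\end{equation}

Suppose that $\mu$ vanishes on an open arc $J$, and let $J_0$ be its open middle third. For all small $y$, the form $dV$ vanishes on the open set
$U=\{(x,s)\in Y\mid x+t(1-s)\in J_0\}$.
Then \eqref{4.1} and \eqref{4.5} contradict Theorem~\ref{t3.4}. Thus $\supp\mu=\T$.

\emph{Step 3. Conclusion.} If $\cM(f_t)$ is empty, then (i) holds by Lemma~\ref{l2.3}\,(ii). Otherwise choose $\mu\in\cM(f_t)$. It has full support and gives full mass to both $I$ and $I'+t$, so these sets have finite complements. By Lemma~\ref{l2.3}\,(i) there is no periodic point. Lemma~\ref{l2.3}\,(ii) and Step~2 then show that every infinite forward or backward orbit is dense. The function $H$ induces a homeomorphism of $\T$, which is H\"older continuous by \eqref{2.1}. The map $H\circ f_t\circ H^{-1}$ is increasing on each arc and preserves Lebesgue measure, so it is a linear interval exchange. Finally, (i) and (ii) exclude each other, because in case (ii) infinite orbits exist.
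\end{proof}

An interval is called \emph{wandering} if all its forward images are defined and pairwise disjoint, and its points do not converge to periodic orbits. Neither alternative in Theorem~\ref{t4.1} allows such an interval.

\begin{corollary}\label{c4.2}
Assume Hypothesis~\ref{h2.1}. For a.e.\ $t$, the map $f_t$ has no wandering interval. If the domain or the range of $f$ omits an arc, then for a.e.\ $t$ every infinite orbit of $f_t$ converges to a periodic orbit.
\end{corollary}

\begin{remark}\label{r4.3}
The exceptional set in Theorem~\ref{t4.1} can be uncountable, as the family studied in \cite{BFG20} shows. Alternative (ii) cannot be dropped, since it holds for almost every $t$ when $f$ is a rotation.

Since no regularity is required, the theorem applies to the return map to a closed transversal of a flow with hyperbolic singularities on a closed orientable surface (cf.\ \cite[Ch.~4]{PM82}), whatever the eigenvalues of the saddles. The maps $f_t$ are then the return maps of the flows obtained by twisting along the transversal. Thus, for almost every twist, no quasi-minimal set of Denjoy or Cherry type meets the transversal.
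\end{remark}

We now turn to dilation surfaces.

\begin{hypothesis}\label{h4.4}
Let $X$ be a connected closed surface obtained from finitely many triangles in $\C$ by gluing their sides in pairs by maps $w\mapsto aw+b$, $a>0$, the two triangles lying on opposite sides of each glued edge. Let $\Sigma$ be the set of vertices.
\end{hypothesis}

Every compact dilation surface with conical singularities has this form after finitely many regular points are added to $\Sigma$. The total angle at each vertex is a positive multiple of $2\pi$. We allow nontrivial holonomy around the vertices.

For each $\theta$, the lines with direction $e_\theta$ define an oriented foliation of $X\setminus\Sigma$. A \emph{saddle connection} is a leaf joining two vertices, possibly equal. Only countably many directions contain one, and the directions of the edges are among them. A closed leaf is \emph{hyperbolic} if its holonomy is a nontrivial dilation.

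\begin{definition}\label{d4.5}
A direction without saddle connections is \emph{Morse--Smale} if every half-leaf either ends at a vertex or converges to a hyperbolic closed leaf. It is \emph{minimal} if every half-leaf either ends at a vertex or is dense in $X$.
\end{definition}

\begin{theorem}\label{t4.6}
Assume Hypothesis~\ref{h4.4}. Then almost every direction on $X$ is either Morse--Smale or minimal.
\end{theorem}

\begin{proof}
\emph{Step 1. The spaces $\cE$ and $\cZ$.} Let $Y=X\setminus\Sigma$. Call a continuous function on $X$ Lipschitz if it is Lipschitz on each triangle. Let $\cZ$ be the closure in $\cH$ of the forms which, near each point of $X$, are differentials of Lipschitz functions. Let $\cE$ be the closure of the differentials of Lipschitz functions defined on all of $X$. Then $dC_0^\infty(Y)\subset\cE$ and $\dim(\cZ/\cE)\le\dim H^1(X;\C)$. Stokes' formula on each triangle gives $[\cE,\cZ]=0$. Thus Hypothesis~\ref{h3.1} holds.

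We fix a direction $\theta$ which has no saddle connection and lies outside the null set of Remark~\ref{r3.5}.

\emph{Step 2. The return map.} Orient the edges by the coordinate transverse to $e_\theta$, and place them as disjoint closed arcs in $\T$. The map $g$ which follows a leaf from one edge to the next is piecewise affine and satisfies Hypothesis~\ref{h2.1}.

The map $g$ has no singular cycle. Indeed, such a cycle describes a closed chain of segments in direction $e_\theta$ which passes through a vertex, where some segments may reduce to a vertex. If one of them has positive length, the chain contains a saddle connection. If none has, the cycle runs through all the corners at one vertex, and none of these corners contains the direction $\pm e_\theta$. This is impossible, since the total angle is at least $2\pi$.

Moreover, all periodic orbits of $g$ are hyperbolic. Otherwise the whole interval of points with the given itinerary would be periodic, and its endpoints would lie on singular cycles.

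\emph{Step 3. Every $\mu\in\cM(g)$ charges each subinterval of each edge.} On each triangle there is a continuous function, constant along the leaves, whose increments along the sides are given by $\mu$. These functions agree across edges up to additive constants. Normalizing them to vanish at a given vertex shows that they also fit together near that vertex. We thus obtain local potentials $V$ on $X$, any two of which differ locally by a constant.

The periods of $V$ do not all vanish. To see this, take a $\mu$-generic point $x$ on an edge. By ergodicity, its leaf returns to that edge at a point $x'$ with $\mu([x,x'])>0$. The leaf segment and $[x,x']$ form a closed curve $\gamma\subset Y$, along which $V$ has period $\pm\mu([x,x'])$.

Each point $p\in X$ has a neighborhood which the leaves through $p$ cut into finitely many half-disks centered at $p$. On each half-disk, $V$ is a continuous monotone function of the transverse coordinate $\xi$, normalized by $\xi(p)=0$. Cover $X$ by finitely many slightly smaller neighborhoods $N_i$ of this kind, with potentials $V_i$. Let $\{\phi_i\}$ be a Lipschitz partition of unity subordinate to this cover.

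For small $y>0$, define $V_i^y$ on each half-disk as the piecewise linear function of $\xi$ which agrees with $V_i$ at the nodes $\xi\in y\Z$. Since $0$ is a node, these pieces form a Lipschitz function on $N_i$, constant along the leaves. Let $m(y)$ be the largest increment of any of these monotone functions between consecutive nodes. Then $m(y)\to0$ as $y\downarrow0$, because $\mu$ has no atoms. The sum of the increments is bounded, so the sum of their squares is $O(m(y))$. Therefore
\begin{equation}\label{4.6}
\int_{N_i}|V_i^y-V_i|^2\le Cy\,m(y),\qquad
\int_{N_i}|dV_i^y|^2\le Cy^{-1}m(y),\qquad dV_i^y(e_\theta)=0,
\end{equation}
where we use the Euclidean metrics of the triangles.

Locally, the function $V+\sum_i\phi_i(V_i^y-V_i)=\sum_i\phi_i\big(V_i^y+(V-V_i)\big)$ is Lipschitz, since each $V-V_i$ is locally constant. Its differential is the globally defined form
\begin{equation}\label{4.7}
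\alpha_y=\sum_i\phi_i\,dV_i^y+\sum_i(V_i^y-V_i)\,d\phi_i\in\cZ .
\end{equation}
Only the second sum contributes to $\alpha_y(e_\theta)$. Hence \eqref{4.6} gives
\begin{equation}\label{4.8}
\cD_{\theta,y}(\alpha_y)\le Cm(y)\to0\quad\text{as }y\downarrow0 .
\end{equation}

The form $\alpha_y$ has the same nonzero period along $\gamma$ as $V$. This period is obtained by integrating against a smooth closed form with compact support in $Y$, Poincar\'e dual to $\gamma$. It is therefore a bounded functional on $\cH$ which vanishes on $\cE$. Consequently $\dist(\alpha_y,\cE)\ge c>0$, with $c$ independent of $y$.

Suppose that $\mu$ vanishes on a subinterval of an edge. Then $V$ is constant on an open set, and $\alpha_y$ vanishes on a fixed smaller open set $U$ for all small $y$. Now \eqref{4.8} contradicts Theorem~\ref{t3.4}.

\emph{Step 4. Conclusion.} If $\cM(g)$ is empty, then $\theta$ is Morse--Smale by Step~2 and Lemma~\ref{l2.3}\,(ii). Otherwise Step~3 and Lemma~\ref{l2.3}\,(i) exclude periodic orbits. By Lemma~\ref{l2.3}\,(ii) and Step~3, every infinite half-orbit of $g$ is then dense in the union of the edges, so $\theta$ is minimal.
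\end{proof}

A \emph{dilation cylinder of angle $\vartheta$} is the quotient of an open sector of angle $\vartheta$, with vertex at the origin, by a map $w\mapsto aw$, $a>1$. A \emph{dilation surface with boundary} is defined as in Hypothesis~\ref{h4.4}, except that some sides are left unglued.

\begin{corollary}\label{c4.7}
(i) On any closed dilation surface, almost every direction which contains a non-dense infinite half-leaf is Morse--Smale. \\
(ii) If a closed dilation surface contains a dilation cylinder of angle at least $\pi$, then almost every direction is Morse--Smale. \\
(iii) On a dilation surface with nonempty boundary, in almost every direction, every half-leaf reaches the boundary, ends at a vertex, or converges to a hyperbolic closed leaf.
\end{corollary}

\begin{proof}
Part (i) is immediate from Theorem~\ref{t4.6}. In (ii), all but countably many directions contain a closed leaf inside the cylinder, so (i) applies.

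For (iii), take a second copy of the surface, with all triangles rotated by $w\mapsto-w$. Glue each free side to its copy by a translation. The result satisfies Hypothesis~\ref{h4.4}. An infinite half-leaf which stays in the original surface is not dense in the new one, so (i) applies again.
\end{proof}

\begin{remark}\label{r4.8}
By Theorem~\ref{t4.6}, Ghazouani's conjecture holds for a given surface if and only if its minimal directions form a null set. Our argument needs an open set which the invariant measure avoids, so it gives no information on that question. It also applies to translation surfaces, where almost every direction is minimal. Any proof of the remaining statement must therefore use the nontriviality of the holonomy, which played no role above.
\end{remark}

\end{document}
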